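\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Exotic spheres and smooth structures on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every even-dimensional exotic sphere occurs as the difference between two smooth complex projective varieties. For each $n\ge 3$ we construct a simply-connected projective $n$-fold $X$ such that the connected sums of $X$ with the homotopy $2n$-spheres are all projective and are pairwise distinct as oriented smooth manifolds. These varieties have ample canonical bundle and the same Chern and Hodge numbers. So the finite ambiguity in Sullivan's classification of K\"ahler manifolds, which according to the Sullivan Conjecture is absent for complete intersections, includes the whole Kervaire--Milnor group for general projective manifolds. In particular, the alpha invariant of a spin projective manifold is not a topological invariant.
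\end{abstract}

\maketitle

\section{Introduction}

By a projective manifold we mean a smooth connected complex projective variety, with its complex orientation. A theorem of Sullivan \cite{sul} (see also \cite{kt}) says that the integral cohomology ring and the Pontryagin classes of a simply-connected projective manifold of complex dimension $n\ge 3$ determine its diffeomorphism type up to finitely many possibilities. The theorem does not say which of these possibilities occur in algebraic geometry. For complete intersections in projective space, the expected answer has long been that only one does.\\

\noindent{\bf The Sullivan Conjecture:} In each dimension $n\ge 3$, the diffeomorphism type of a complete intersection is a function of its total degree, Pontryagin classes and Euler characteristic.\\

Kreck and Traving proved this when the total degree is highly divisible \cite{kre}, and Crowley and Nagy proved it for $n=4$ \cite{crna}. Recent preprints of Shen \cite{shen} and Hu \cite{hu} treat further low dimensions and the general case respectively.

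The simplest way for a statement of this kind to fail is through the group $\Theta_{2n}$ of oriented homotopy $2n$-spheres \cite{km}. If $\Sigma\in\Theta_{2n}$, then $X$ and $X\#\Sigma$ are related by a homeomorphism which preserves the stable tangent bundle. Baraglia \cite{bar} tested the conjecture against the alpha invariant, which detects the Hitchin spheres when $n=1\;({\rm mod}\;4)$. He found that for spin complete intersections it is determined by the total degree and the Pontryagin classes. Exotic spheres are excluded in other classical situations too. A K\"ahler manifold homeomorphic to $\CP^n$ is isomorphic to $\CP^n$ \cite{hk,yau}, and by Siu's rigidity theorem \cite{siu} the exotic complex hyperbolic manifolds $M\#\Sigma$ of Farrell and Jones \cite{fj} are not K\"ahler. Homeomorphic but non-diffeomorphic algebraic surfaces have been known since Donaldson \cite{don}, but that is a phenomenon of gauge theory.

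This raises the question of which exotic spheres can separate two projective manifolds. Our main result is that all of them can, and that a single topological manifold in each dimension suffices.

\begin{theorem}\label{thm:main}
For every $n\ge 3$ there is a simply-connected spin projective manifold $X$ of complex dimension $n$ with the following properties.
\begin{itemize}
\item[(i)] For every $\Sigma\in\Theta_{2n}$, the connected sum $X\#\Sigma$ is orientation-preservingly diffeomorphic to a projective manifold $X_\Sigma$.
\item[(ii)] If $\Sigma\neq\Sigma'$, there is no orientation-preserving diffeomorphism from $X_\Sigma$ to $X_{\Sigma'}$. If $\Sigma$ is exotic, then $X_\Sigma$ is not diffeomorphic to $X$ with either orientation.
\item[(iii)] The $X_\Sigma$ have ample canonical bundle, and they all have the same Chern numbers and Hodge numbers.
\end{itemize}
\end{theorem}

For example, $\Theta_{10}$ has order $6$ and $\Theta_{20}$ has order $24$, and $\Theta_{2p(p-1)-2}$ has an element of order $p$ for each odd prime $p$. Unlike the Brieskorn spheres, an exotic sphere of even dimension never bounds a parallelisable manifold. It represents a non-zero element of the cokernel of the $J$-homomorphism. Theorem \ref{thm:main} shows that any smooth classification of simply-connected projective manifolds has to detect all of these elements. Applied to a Hitchin sphere, it shows that Baraglia's theorem does not extend to general projective manifolds.

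\begin{corollary}\label{cor:alpha}
Let $n\ge 5$ and $n=1\;({\rm mod}\;4)$. There are homeomorphic simply-connected spin projective $n$-folds $X,X'$, with the same Pontryagin classes, Chern numbers and Hodge numbers, such that $\alpha(X)=0$ and $\alpha(X')=1$. The manifold $X$ has a Riemannian metric of positive scalar curvature and $X'$ does not.
\end{corollary}

Theorem \ref{thm:main} follows by surgery from a realisation theorem for the stable stem $\pi^s_{2n}$. We write $\Omega_*(B;\xi)$ for the bordism groups of manifolds with a map to $B$ whose stable normal bundle is identified with the pullback of $\xi$.

\begin{theorem}\label{thm:bordism}
For every $n\ge 3$ there are a simply-connected space $B$, a stable complex vector bundle $\xi$ on $B$ and projective $n$-folds $X_\sigma$, $\sigma\in\pi^s_{2n}$, with $n$-connected normal maps to $(B,\xi)$, such that
\[
[X_\sigma]=[X_0]+\sigma\in\Omega_{2n}(B;\xi).
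\]
Moreover, no framed exotic sphere represents zero in $\Omega_{2n}(B;\xi)$.
\end{theorem}

The proof uses no computation of $\pi^s_{2n}$. Motivic homotopy theory represents each $\sigma$ by a polynomial map between affine varieties; this way of making torsion classes algebraic is used by Asok, Fasel and Hopkins \cite{afh}. From the polynomial map we obtain a compact cycle representing $\sigma$ in a smooth affine variety $Y$. The main task is to turn this cycle into a projective variety, although $Y$ contains none of positive dimension. To do so we compactify $Y$ by a root stack, which approximates $Y$ from the point of view of finite coefficients \cite{csst}. We then write down a system of equations whose solutions can be made holomorphic, have no isotropy, and represent the given cycle modulo a highly divisible class. The system is a local and iterated form of Kawamata's covering trick \cite{kaw}. The element $\sigma$ enters the holomorphic equations only through a torsion line bundle on a divisor at infinity, so it has no effect on numerical invariants. As in the work of Kreck and Traving, high divisibility removes the error terms.

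Section \ref{sec:bordism} contains the surgery results that we need, including a criterion for $X\#\Sigma$ to differ from $X$. The affine variety is constructed in Section \ref{sec:affine}. The equations are studied topologically in Section \ref{sec:equations} and made holomorphic in Section \ref{sec:holo}. Section \ref{sec:main} proves the two theorems, and Section \ref{sec:alpha} returns to the alpha invariant.

\section{Normal bordism and homotopy spheres}\label{sec:bordism}

Fix $n\ge 3$. Let $\xi$ be an oriented stable vector bundle on a connected space $B$. A \emph{normal map} is a map $X\to B$ from a closed manifold, together with an identification of the stable normal bundle of $X$ with the pullback of $\xi$. The bordism groups $\Omega_*(B;\xi)$ of normal maps are the homotopy groups of the Thom spectrum $B^\xi$. The inclusion of a point gives a homomorphism $\pi^s_*\to\Omega_*(B;\xi)$, and we use the same letter for an element and its image. Every homotopy sphere $\Sigma$ has a stable framing \cite{km}. If $\sigma$ is the resulting class, then $X\#\Sigma$ has a normal map representing $[X]+\sigma$.

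\begin{theorem}[Kreck {\cite[Theorems C and D]{kre}}]\label{thm:kreck}
Let $X,X'$ be closed simply-connected $2n$-manifolds with the same Euler characteristic. Suppose that they have bordant $n$-connected normal maps to $(B,\xi)$. Then they become orientation-preservingly diffeomorphic after connected sum with copies of $S^n\times S^n$. No such copies are needed if $n$ is odd or if $X$ has $S^n\times S^n$ as a connected summand.
\end{theorem}

Kreck's formulation is obtained by replacing $B$ with the $n$-th Moore--Postnikov stage of $B\to BSO$.

We say that a statement holds for \emph{sufficiently divisible} $k$ if it holds for all positive multiples of some positive integer. Let $\psi_k:\CP^d\to\CP^d$ be the map which raises each coordinate to the $k$-th power. If $\cF$ is a bundle of spectra over $\CP^d$, let $\Gamma(\cF)$ be its spectrum of sections.

\begin{lemma}\label{lem:power}
Suppose that the fibre of $\cF$ has finite homotopy groups and that $\gamma\in\pi_i\Gamma(\cF)$ restricts to zero at a point. Then $\psi_k^*\gamma=0$ in $\pi_i\Gamma(\psi_k^*\cF)$ for sufficiently divisible $k$.
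\end{lemma}
\begin{proof}
If $\gamma$ vanishes on $\CP^{j-1}$, where $j\geq 1$, then its restriction to $\CP^j$ comes from the finite group $H^{2j}(\CP^j,\CP^{j-1};\pi_{i+2j}\cF)$. On this group $\psi_k^*$ is multiplication by $k^j$. So $\psi_k^*\gamma$ vanishes on $\CP^j$ for sufficiently divisible $k$. The lemma follows by induction on $j$, since $\psi_{kk'}=\psi_k\psi_{k'}$.
\end{proof}

We now define a characteristic class whose vanishing prevents homotopy spheres from bounding. Let $BO\langle n+1\rangle$ be the $n$-connected cover of $BO$, and let $R=\tau_{\le 2n}MO\langle n+1\rangle$ be the Postnikov truncation of its Thom spectrum. This is an $E_\infty$ ring spectrum. Put $bso=\tau_{\ge 2}ko$. The obstruction to $R$-orientability is a map of spectra $bso\to bgl_1R$. It is null on the $n$-connected cover, so it factors through $\mathcal{P}=\tau_{\le n}bso$.

The homotopy groups of $bgl_1R$ are finitely generated. They are finite in degrees at most $n+1$ and zero above degree $2n+1$. The rational cohomology of $\mathcal P$ vanishes above degree $n$. Therefore $[\mathcal P,bgl_1R]$ is finite, and our map factors through $\mathcal P/m$ for some $m\geq 1$. The reduction map $\mathcal P/2m\to\mathcal P/m$ is zero on $\pi_{n+1}$, because the torsion of $\pi_n ko$ is killed by $2$. Neither spectrum has any higher homotopy. We therefore obtain a factorisation
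\[
bso\xrightarrow{\ \omega\ }\cQ=\tau_{\le n}(\mathcal P/2m)\longrightarrow bgl_1R.
\]
The homotopy groups of $\cQ$ are finite and lie in degrees $2,\dots,n$. An oriented stable bundle $\xi$ on $B$ has a class $\omega(\xi)\in\cQ^0(B)$, which is additive in $\xi$. Since $\pi_2bso\cong\pi_2\cQ$, the vanishing of $\omega(\xi)$ implies that of $w_2(\xi)$.

Fix a positive integer $\ell$ which annihilates the identity map of $\cQ$ and the torsion subgroup of $\pi_{2n}R$, and which satisfies
\begin{equation}\label{equ:omega}
\omega(L\otimes L'^{\,\ell})=\omega(L)
\end{equation}
for all complex line bundles $L,L'$. It is enough to arrange (\ref{equ:omega}) for the two hyperplane bundles on $\CP^n\times\CP^n$. This is done by Lemma \ref{lem:power}, applied to the constant bundle whose fibre is the function spectrum $F(\CP^n_+,\cQ)$.

\begin{proposition}\label{prop:inertia}
Suppose that $\omega(\xi)=0$, and let $\Sigma\in\Theta_{2n}$ be exotic.
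\begin{itemize}
\item[(i)] For any framing, $\Sigma$ is non-zero in $\Omega_{2n}(B;\xi)$.
\item[(ii)] Let $X\to B$ be an $n$-connected normal map with $[X]\in\ell\,\Omega_{2n}(B;\xi)$. Then $X\#\Sigma$ is not diffeomorphic to $X$ with either orientation.
\end{itemize}
\end{proposition}
\begin{proof}
Frame $\Sigma$ and let $\bar\sigma$ be its class in $\pi_{2n}R=\pi_{2n}MO\langle n+1\rangle$. If $\bar\sigma=0$, then Theorem \ref{thm:kreck} shows that $\Sigma$ lies in the inertia group of a connected sum of copies of $S^n\times S^n$. That group is trivial \cite{kos}. So $\bar\sigma$ is a non-zero torsion element, and by the choice of $\ell$ it is not divisible by $\ell$.

A null-homotopy of $\omega(\xi)$ gives a Thom class $B^\xi\to R$. This induces a homomorphism $\Omega_{2n}(B;\xi)\to\pi_{2n}R$ sending $[\Sigma]$ to $\bar\sigma$, which proves (i).

In the same way, a closed oriented $2n$-manifold $Z$ with a null-homotopy $t$ of $\omega(\nu_Z)$ has a bordism invariant $\lambda(Z,t)\in\pi_{2n}R$. The homotopy classes of null-homotopies for $X$ form a torsor under $\cQ^{-1}(X)$. The map $X\to B$ is $n$-connected and $\cQ$ has no homotopy above degree $n$, so $\cQ^{-1}(B)\to\cQ^{-1}(X)$ is onto. Hence every $t$ is pulled back from $B$, and $\lambda(X,t)$ is divisible by $\ell$ for \emph{every} $t$. The same then holds for $X$ with the opposite orientation. On the other hand, $X\#\Sigma$ has a null-homotopy with invariant $\lambda(X,t)+\bar\sigma$, and this is not divisible by $\ell$.
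\end{proof}

Our bordism classes will arise as follows. Let $E$ be a complex vector bundle on an oriented manifold $Z$, with a section whose zero set is compact. The zero set of a small transverse perturbation defines a class in $\Omega_*(Z;E-TZ)$, which we call the \emph{class of the section}. It is unchanged by homotopies whose total zero set is compact. The same definition applies to an orbifold $Z$, provided that all zeros have trivial isotropy. The class then lies in the bordism of the classifying space of $Z$.

\section{Stable stems and affine varieties}\label{sec:affine}

This section is devoted to the following result.

\begin{proposition}\label{prop:affine}
For some $q$ there are a projective manifold $\bar Y$ of dimension $n+q$, a simple normal crossing divisor $D\subset\bar Y$, reduced divisors $D^1,\dots,D^q$ with union $D$, and algebraic line bundles $L_1,\dots,L_q$ on $\bar Y$, with the following properties. Put
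\[
Y=\bar Y\setminus D,\qquad \kappa=L_1+\dots+L_q-T\bar Y.
\]
\begin{itemize}
\item[(i)] $Y$ is simply-connected, and $\kappa|_Y$ is stably trivial as a real bundle.
\item[(ii)] For every $\sigma\in\pi^s_{2n}$ there are $C^\infty$ sections $\phi_j$ of $L_j$, with $\phi_j$ nowhere zero on $D^j$, such that the class of $(\phi_1,\dots,\phi_q)$ in $\Omega_{2n}(Y;\kappa)$ is $\sigma$.
\end{itemize}
\end{proposition}

We use motivic homotopy theory over $\mathbb C$, with the convention $S^{i,j}=S^{i-j}\wedge\mathbb G_m^{\wedge j}$. Let $\mathbb S$ be the motivic sphere spectrum and let $\mathrm{Re}$ denote Betti realisation. The next lemma is a consequence of the work of Levine.

\begin{lemma}\label{lem:levine}
Realisation gives a surjection $[S^{2n,n+1},\mathbb S]\to\pi^s_{2n}$.
\end{lemma}
\begin{proof}
Let $f_j\mathbb S$ and $s_j\mathbb S$ be the effective covers and the slices of $\mathbb S$. For $j>0$ the spectrum $f_j\mathbb S$ is torsion, because $\mathbb S_{\mathbb Q}$ is the rational motivic Eilenberg--MacLane spectrum \cite[\textsection 16.2]{cd}. By \cite[Theorem 7.1]{lev}, realisation gives an isomorphism $[S^{i,0},E]\cong\pi_i\mathrm{Re}(E)$ for every effective torsion spectrum $E$. Taking $E=S^{-n-1,-n-1}\wedge f_{n+1}\mathbb S$, we get
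\[
[S^{2n,n+1},\mathbb S]=[S^{2n,n+1},f_{n+1}\mathbb S]\cong\pi_{2n}\mathrm{Re}(f_{n+1}\mathbb S).
\]
It is now enough to show that $\pi_{2n}\mathrm{Re}(s_j\mathbb S)=0$ for $0\le j\le n$. The computation of the slices in \cite[\textsection 8]{lev} and \cite[Theorem 2.12]{rso} identifies this group with the Adams--Novikov group $\mathrm{Ext}^{2j-2n,2j}_{MU_*MU}(MU_*,MU_*)$. For $j<n$ the cohomological degree is negative. For $j=n$ the group is $\mathrm{Ext}^{0,2n}$, which is zero.
\end{proof}

Next we need an affine variety built from copies of $S^{2,2}$. For $h\ge 1$, put $b(y)=(y-1)\cdots(y-h)$ and
\[
G=\{(x,y,w)\in\mathbb A^3 \; | \; x\,b(y)\,w=x+y\}.
\]
The line $x+y=0$ meets each of the $h+1$ components of the curve $x\,b(y)=0$ transversally, at a smooth point of the curve. Let $\bar G$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at these $h+1$ points. Then $G$ is the complement of a divisor in $\bar G$.

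\begin{lemma}\label{lem:G}
The surface $G$ is simply-connected, and $H_2(G;\mathbb Z)\to H_2(\bar G;\mathbb Z)$ is zero. The motivic suspension spectrum of $G$ is a wedge of $h$ copies of $S^{2,2}$.
\end{lemma}
\begin{proof}
The surface $G$ is the union of the open set $G_0=\mathbb G_m\times(\mathbb A^1\setminus\{1,\dots,h\})$ and $h+1$ disjoint affine lines. The function $x\,b(y)$ vanishes to order one along these lines. Their meridians are thus the meridians of the components of $x\,b(y)=0$, which normally generate $\pi_1(G_0)$. So $\pi_1(G)=1$.

By homotopy purity, $\Sigma^\infty G$ is the cofibre of a map
\[
\bigvee_{h+1}S^{1,1}\longrightarrow\Sigma^\infty G_0\simeq\bigvee_{h+1}S^{1,1}\vee\bigvee_hS^{2,2}.
\]
The first component is a matrix over $[\mathbb S,\mathbb S]=\mathbb Z$ \cite{mor}. It is invertible because $H_1(G;\mathbb Z)=0$. Hence $\Sigma^\infty G\simeq\bigvee_hS^{2,2}$. It also follows that $H_2(G;\mathbb Z)$ is generated by the small tori $|x|=|y-i|=\varepsilon$ in $G_0$. These bound in $\bar G$, since the points $(0,i)$ have not been blown up.
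\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:affine}]
Choose $h\ge1$ generators of $\pi^s_{2n}$. By Lemmas \ref{lem:levine} and \ref{lem:G}, there is a stable motivic map $G\wedge(\mathbb P^1)^{\wedge(n-1)}\to\mathbb S$ whose realisation induces a surjection
\begin{equation}\label{equ:onto}
H_2(G;\mathbb Z)=\pi_2(G)\longrightarrow\pi^s_{2n}.
\end{equation}
By compactness \cite[Theorem 5.2]{voe}, it comes from an unstable map
\[
G\wedge(\mathbb P^1)^{\wedge m}\to(\mathbb P^1)^{\wedge p},\qquad m=n-1+p,
\]
for some $p>n$. The target is equivalent to the affine quadric $Q_{2p}$ with equation $\sum_{i=1}^px_iy_i=z(1-z)$ \cite[Theorem 2]{adf}. Every motivic homotopy class of maps from a smooth affine variety to $Q_{2p}$ contains a morphism \cite[Theorem 4.2.2]{ahw}.

Let $J$ be the complement of the diagonal in $\mathbb P^1\times\mathbb P^1$. It is an affine quadric surface, and it retracts onto the graph $S$ of the antipodal map. Put $U=G\times J^m$ and map each factor $J$ to $\mathbb P^1$ by the first projection. We obtain a morphism
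\[
F=(x,y,z):U\to Q_{2p}.
\]
The connected group $SO_{2p+1}$ acts transitively on $Q_{2p}$. After composing $F$ with a general element, we may assume that $Z'=\{x=0,\ z=1\}\subset U$ is empty or smooth of codimension $p$.

Let $U'=U\times\mathbb A^{p(p+1)}$, with coordinates $v_{ij}$ on the second factor. Define $Y$ to be the set of points of $U'$ over $U\setminus Z'$ which satisfy
\begin{equation}\label{equ:Y}
x_i+v_{i0}(1-z)^2+\sum_{j=1}^pv_{ij}x_j^2=0,\qquad 1\le i\le p.
\end{equation}
These equations are transverse and make $Y$ an affine space bundle over $U\setminus Z'$. So $Y\to U'$ is $(2p-1)$-connected, and in particular $Y$ is simply-connected. Near $Z'$ we have $1-z=O(|x|)$. When $v$ is bounded, (\ref{equ:Y}) then gives $|x|=O(|x|^2)$, which forces $x=0$ close to $Z'$. It follows that $Y$ is closed in $U'$.

The variety $U'$ has $q=1+m+p(p+1)$ factors $U_j$, each equal to $G$, $J$ or $\mathbb A^1$. One checks that $\dim Y=n+q$. Let $\bar U_j$ be $\bar G$, $\mathbb P^1\times\mathbb P^1$ or $\mathbb P^1$ respectively. By resolution of singularities, $Y$ has a smooth projective compactification $\bar Y$ which maps to $\prod_j\bar U_j$ and has simple normal crossing boundary $D$. Let $D^j$ be the reduced preimage of $\bar U_j\setminus U_j$. These divisors cover $D$ because $Y$ is closed in $U'$.

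Given $\theta\in H_2(G;\mathbb Z)$, we choose a compact oriented submanifold of real codimension two in each $U_j$. In $G$ we take a connected surface $T$ representing $\theta$, in $J$ we take $S$, and in $\mathbb A^1$ we take the origin. Each is the transverse zero set of a $C^\infty$ section $\phi_j$ of an algebraic line bundle $L_j$ on $\bar U_j$. On $\bar G$ this bundle is trivial by Lemma \ref{lem:G}, so none of the $L_j$ depends on $\theta$. Pull these data back to $\bar Y$.

Each $U_j$ is a smooth affine hypersurface, and $Y$ has trivial normal bundle in $U'$. So $TY$ is stably trivial. On a factor $J$ the bundle $L_j$ has degree $\pm2$ on $S$, and so it is stably trivial as a real bundle. On the other factors $L_j|_{U_j}$ is trivial. This proves (i).

For (ii) we may compute in $U'$, since $2p-1\ge 2n+1$. The class of $(\phi_j)$ is represented by the intersection of $Y$ with $K=T\times S^m\times\{0\}$. By (\ref{equ:Y}), this is the preimage under $F|_K$ of $\{x=0,\ z=0\}\subset Q_{2p}$, framed by $x$. The quadric retracts onto the sphere $\{y=\bar x,\ z\in\mathbb R\}$, which meets $\{x=0,\ z=0\}$ transversally in one point. So we are applying the Pontryagin--Thom construction to $F|_K:K\to Q_{2p}\simeq S^{2p}$.

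Since $G$ is simply-connected, $T\to G$ factors up to homotopy through a degree one map $T\to S^2$. Hence $F|_K$ is homotopic to a degree one map $K\to S^{2n+2p}$ followed by the image of $\theta$ under (\ref{equ:onto}). The preimage is therefore bordant to a framed manifold lying in a ball of $K$. It represents the image of $\theta$, up to a sign which does not depend on $\theta$. As (\ref{equ:onto}) is onto, this proves (ii).
\end{proof}

From now on we fix one choice of the sections $\phi_j$ for each $\sigma\in\pi^s_{2n}$.

\section{A system of equations on a root stack}\label{sec:equations}

Let $D_1,\dots,D_c$ be the components of $D$, and let $t_i$ be the canonical section of $\cO(D_i)$. For $N\ge 1$, the root stack $\cY_N$ is the complex orbifold obtained from $\bar Y$ by adjoining line bundles $\cD_i$ and sections $u_i$ with
\[
\cD_i^N=\cO(D_i),\qquad u_i^N=t_i.
\]
It can be described concretely. Let $\tilde Y$ consist of a point of $\bar Y$, unit vectors $e_i$ in the fibres of the $\cO(D_i)$, and numbers $u_i\in\mathbb C$ such that $t_i=u_i^Ne_i$. This is a closed manifold. The torus $\mathbb T=(S^1)^c$ acts on it by $(e_i,u_i)\mapsto(\lambda_i^{-N}e_i,\lambda_iu_i)$, and $\cY_N=[\tilde Y/\mathbb T]$. In particular, we have stably
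\begin{equation}\label{equ:tangent}
T\cY_N=T\bar Y+\sum_i(\cD_i-\cD_i^N).
\end{equation}
The isotropy group of a point has one factor $\mathbb Z_N$ for each $D_i$ through that point. This factor acts faithfully on $\cD_i$ and trivially on the other $\cD_{i'}$. The classifying space $B\cY_N$ is the Borel construction of $\tilde Y$. It has finite type and the same rational cohomology as $\bar Y$.

\begin{lemma}\label{lem:root}
The space $B\cY_N$ is simply-connected. For sufficiently divisible $N$, the class $\omega(\kappa)$ vanishes on $B\cY_N$.
\end{lemma}
\begin{proof}
The complement of $Y$ in $\cY_N$ has real codimension two, so $\pi_1(Y)\to\pi_1(B\cY_N)$ is onto.

For the second statement we follow the idea of \cite{csst}. Consider a small polydisc in $\bar Y$ centred at a point where $b$ branches of $D$ meet. Over it, $Y\to B\cY_N$ is equivalent to $B\mathbb Z^b\to B(\mathbb Z_N)^b$. For finite coefficients $C$ we have $\varinjlim_NH^*((\mathbb Z_N)^b;C)=H^*(\mathbb Z^b;C)$, where $N$ is ordered by divisibility. The Leray spectral sequence over the compact space $\bar Y$ then gives $\varinjlim_NH^*(B\cY_N;C)=H^*(Y;C)$. Induction on the Postnikov tower of $\cQ$ gives $\varinjlim_N\cQ^0(B\cY_N)=\cQ^0(Y)$. Finally, $\omega(\kappa)$ vanishes on $Y$ by Proposition \ref{prop:affine}(i).
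\end{proof}

Fix such an $N$ which is also a multiple of $\ell$. Choose a multiple $a$ of the order of $\pi^s_{2n}$ with $a>n+q$, and set
\[
W=\bar Y\times\CP^a,\qquad \cW=\cY_N\times\CP^a,\qquad B=B\cY_N\times\CP^a,\qquad d=\dim W.
\]
The factor $\CP^a$ will supply the Lefschetz theorem in Section \ref{sec:holo}. We keep the same names for pullbacks of divisors, bundles and sections. Let $A$ be the tensor product of a very ample line bundle on $\bar Y$ with $\cO_{\CP^a}(1)$.

Choose $e\ge 2d$ with $e+1$ divisible by $\ell$. Put $r=ce$ and $\mu=N^r$, and partition $\{1,\dots,r\}$ into blocks $I_1,\dots,I_c$ of size $e$. For each $i$ choose $j(i)$ with $D_i\subseteq D^{j(i)}$. Let $\tau_j$ be the canonical section of $\cO(D^j)$. For $1\le j\le q$ and $b\in I_i$, define a line bundle with a section on $\cW$ by
\[
(R_{j,b},\rho_{j,b})=\begin{cases}(\cO(D^j)\otimes\cD_i,\ \tau_ju_i)&\text{if } j=j(i),\\ (\cO(D^j),\ \tau_j)&\text{otherwise.}\end{cases}
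\]
The section $\rho_{j,b}$ vanishes exactly over $D^j$, and it divides $\tau_j^2$.

Now let $H$ be a $C^\infty$ line bundle on $W$. Define recursively
\[
E_{j,0}=H,\qquad V_{j,b}=E_{j,b-1}\otimes R_{j,b}^{-1},\qquad E_{j,b}=V_{j,b}^N\qquad(1\le b\le r).
\]
The $E_{j,b}$ are line bundles on $W$, while the $V_{j,b}$ are line bundles on $\cW$. Let $\mathbf V$ be the total space of $\bigoplus_{j,b}V_{j,b}$, with fibre coordinates $y_{j,b}$. Choose $C^\infty$ sections $g_{j,b}$ of $E_{j,b}$ for $0\le b<r$ and $g_{j,r}$ of $L_j\otimes E_{j,r}$ over $W$. For each $j$ consider the following $r+1$ equations on $\mathbf V$. Here and below we omit the index $j$ when it is fixed.
\begin{equation}\label{equ:system}
\begin{aligned}
\epsilon_0&:=\rho_1y_1-g_0=0,\\
\epsilon_b&:=\rho_{b+1}y_{b+1}-y_b^N-g_b=0\qquad(0<b<r),\\
\epsilon_r&:=\phi\,y_r^N+g_r=0.
\end{aligned}
\end{equation}
Over $D^j$ these equations become
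\begin{equation}\label{equ:boundary}
g_0=0,\qquad y_b^N=-g_b\quad(0<b<r),\qquad \phi\,y_r^N=-g_r.
\end{equation}
Away from $D^j$ the variables can be eliminated. Put $\delta_0=1$ and $\delta_b=(\delta_{b-1}\rho_b)^N$, and define sections over $W$ by
\begin{equation}\label{equ:F}
F_0=g_0,\qquad F_b=F_{b-1}^N+\delta_bg_b\quad(0<b<r),\qquad F_r=\phi F_{r-1}^N+\delta_rg_r.
\end{equation}
The first $r$ equations say that $y_b=F_{b-1}/(\delta_{b-1}\rho_b)$, and then $\epsilon_r=F_r/\delta_r$. So away from $D^j$ the system describes the zero set of the single section $F_r$ of $L_j\otimes H^\mu$.

\begin{definition}
The sections $g_{j,b}$ are \emph{admissible} if, for each $i$, the $e$ sections $g_{j(i),b}$ with $b\in I_i$ have no common zero on $D_i$.
\end{definition}

Since $e\ge2d$, general sections are admissible, and any two admissible choices are joined by a path of admissible choices.

\begin{lemma}\label{lem:compact}
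For admissible sections, the common zero set $M\subset\mathbf V$ of the $q$ systems (\ref{equ:system}) is compact. Its points have trivial isotropy, and $M\to W$ has finite fibres.
\end{lemma}
\begin{proof}
Near $D^j$ the section $\phi_j$ is non-zero, so the last equation bounds $y_r$. The preceding equations then bound $y_{r-1},\dots,y_1$ in turn. Away from $D^j$ the $y_b$ are continuous functions on the base. Hence $M$ is compact, and the fibres are finite by (\ref{equ:boundary}).

At a point of $M$ over $D_i$, admissibility and (\ref{equ:boundary}) give $y_{j(i),b}\neq0$ for some $b\in I_i$. The isotropy group of the point of $\cW$ acts on this coordinate through a faithful character of its $i$-th factor. This applies to every $D_i$ through the point, so only the identity fixes the given point of $M$.
\end{proof}

Finally, we add one more equation $s=0$, where $s$ is a section of $T\CP^a\otimes H$. The bounds in Lemma \ref{lem:compact} are uniform in compact families. So the full system has a class
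\[
z_\sigma(H)\in\Omega_{2n}(B;\xi(H))
\]
which does not depend on $s$ or on the admissible sections $g_{j,b}$. Here
\begin{equation}\label{equ:xi}
\xi(H)=\sum_j\Big(\sum_{b=0}^{r-1}E_{j,b}+L_j\otimes E_{j,r}-\sum_{b=1}^rV_{j,b}\Big)+T\CP^a\otimes H-T\cW.
\end{equation}
The bundle $\xi(H)$ is the same for all $\sigma$, since $\sigma$ enters only through the $\phi_j$.

\begin{lemma}\label{lem:trivial}
If $H$ is the trivial bundle, then $z_\sigma(H)=\sigma$.
\end{lemma}
\begin{proof}
Take $g_{j,0}=1$, and take the other $g_{j,b}$ admissible and very small. By (\ref{equ:boundary}) there are no solutions over $D$. After eliminating the variables we are left with $s$ and the sections $F_{j,r}$, which are arbitrarily close to the $\phi_j$. Let $s$ be a holomorphic vector field on $\CP^a$ with $a+1$ non-degenerate zeros. By Proposition \ref{prop:affine}(ii), each zero contributes $\sigma$. So $z_\sigma(H)=(a+1)\sigma=\sigma$.
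\end{proof}

\begin{proposition}\label{prop:congruence}
Let $\ell'$ be a positive integer. For sufficiently divisible $k$ we have $\omega(\xi(A^k))=0$, and
\[
z_\sigma(A^k)-\sigma\in\ell'\,\Omega_{2n}(B;\xi(A^k))\qquad\text{for all }\sigma\in\pi^s_{2n}.
\]
\end{proposition}
\begin{proof}
Suppose that $\ell$ divides $k$. Then $A^k$, the $E_{j,b}$ and the $\cO(D^j)$ are all $\ell$-th powers on $B$. By (\ref{equ:omega}) and the Euler sequence, $\omega(T\CP^a\otimes A^k)=\omega(T\CP^a)$. Also $\omega(\cD_i^{-1})=\omega(\cD_i)$, because these bundles are isomorphic over $\mathbb R$. Equations (\ref{equ:omega}), (\ref{equ:tangent}) and (\ref{equ:xi}) now give
\[
\omega(\xi(A^k))=\omega(\kappa)-(e+1)\sum_i\omega(\cD_i).
\]
This is zero by the choices of $N$ and $e$.

For the congruence we let $H$ vary in a family. Put $P=\CP^d$ and form the same equations over $W\times P$, with $H=\cO_P(k)$. Admissible sections still exist and are unique up to homotopy, since $D_i\times P$ has real dimension $4d-2\le 2e-2$. We obtain a class
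\[
\zeta_k\in\Omega_{2n+2d}\big(B\times P;\,\xi(\cO_P(k))-TP\big)\cong\pi_{2n}\Gamma(\cF_k).
\]
Here $\cF_k$ is the bundle of spectra over $P$ obtained by forming the Thom spectrum of $\xi(\cO_P(k))$ along each copy of $B$. The isomorphism is Atiyah duality for $P$ \cite[\textsection 18.6]{ms}. Under it, pullback of sections corresponds to transverse pullback of manifolds. Hence $\cF_{kk'}=\psi_{k'}^*\cF_k$ and $\zeta_{kk'}=\psi_{k'}^*\zeta_k$.

Fix a point $b_0\in B$. Lemma \ref{lem:power}, applied to the spectrum classifying oriented stable spherical fibrations, gives $k_0$ such that $\xi(\cO_P(k_0))$ is fibre homotopy trivial on $\{b_0\}\times P$. A trivialisation of degree one turns $\sigma$ into a class $\tilde\sigma\in\pi_{2n}\Gamma(\cF_{k_0})$. This class comes from $\{b_0\}\times P$ and has value $\sigma$ at each point of $P$. By Lemma \ref{lem:trivial}, $\zeta_{k_0}-\tilde\sigma$ vanishes at a point of $P$. Applying Lemma \ref{lem:power} to $\cF_{k_0}/\ell'$, we find that
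\[
\zeta_k-\psi_{k'}^*\tilde\sigma\in\ell'\,\pi_{2n}\Gamma(\cF_k),\qquad k=k_0k',
\]
for sufficiently divisible $k'$.

Choose a smooth map $\iota:W\to P$ with $\iota^*\cO_P(1)\cong A$. Transverse intersection with the graph of $\iota$ is a homomorphism
\[
\pi_{2n}\Gamma(\cF_k)\to\Omega_{2n}(B;\xi(A^k)).
\]
Admissible sections restrict to admissible sections on the graph, so $\zeta_k$ maps to $z_\sigma(A^k)$. On classes coming from $\{b_0\}\times P$ the homomorphism is evaluation at $\iota(b_0)$, so $\psi_{k'}^*\tilde\sigma$ maps to $\sigma$. This proves the congruence for each of the finitely many $\sigma$.
\end{proof}

\section{Holomorphic solutions}\label{sec:holo}

In this section we fix $\sigma$ and take $H=A^k$ with $k$ large. The equations (\ref{equ:system}) involve the non-holomorphic sections $\phi_j$. We show that the $g_{j,b}$ can nevertheless be chosen so that the zero set is a projective variety.

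\begin{proposition}\label{prop:M}
For large $k$ there are admissible sections $g_{j,b}$ with the following properties.
\begin{itemize}
\item[(i)] The zero set $M$ is cut out transversally. It is a smooth projective variety of dimension $n+a$, and its complex structure induces the stable complex structure given by the equations.
\item[(ii)] The map $M\to W$ is a finite morphism, and the image of $[M]$ is Poincar\'e dual to $\prod_jc_1(L_j\otimes H^\mu)$.
\item[(iii)] The map $M\to B$ is $(a-q)$-connected.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of sections.} Fix $j$ and work on the neighbourhood $\{\phi\neq0\}$ of $D^j$. There the smooth bundle $H$ has a unique holomorphic structure $H'$ for which multiplication by $\phi$ is a holomorphic isomorphism $H'^{\,\mu}\to L\otimes H^\mu$. Indeed, if $\phi$ is given by a function $\varphi$ in a holomorphic frame of $L$, then the holomorphic sections of $H'$ are $\varphi^{-1/\mu}$ times those of $H$. Thus $H'=\Lambda\otimes H$, where $\Lambda$ is independent of $k$ and is pulled back from an open subset of $\bar Y$.

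Over this neighbourhood we use $H'$ to give holomorphic structures to all the $V_b$ and to the $E_b$ with $b<r$. On $L\otimes E_r$ we keep the structure coming from $H$. Then every term of (\ref{equ:system}) other than the $g_b$ is holomorphic near $D^j$.

Choose $\beta\ge 2r+2$, independent of $k$, such that $\delta_r\tau^2$ divides $\tau^\beta$. Let $\Delta\subset W$ be the projective scheme $\tau^\beta=0$. The bundle $\Lambda|_\Delta$ is algebraic by GAGA. So for large $k$:
\begin{itemize}
\item the bundles $E_0,\dots,E_{r-1}$ and $L\otimes E_r$ are globally generated on $\Delta$;
\item the bundle $L\otimes H^\mu(-\Delta)$ is globally generated on $W$;
\item every holomorphic section of $L\otimes H^\mu$ on $\Delta$ extends to $W$.
\end{itemize}
Take holomorphic sections $\gamma_0,\dots,\gamma_r$ on $\Delta$ of the bundles in the first item. Substituting them in (\ref{equ:F}) gives a holomorphic section of $L\otimes H^\mu$ on $\Delta$. Let $f$ be a holomorphic extension of it to $W$. The possible tuples $(\gamma_0,\dots,\gamma_r,f)$ form an affine space bundle over a vector space.

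For $b<r$, let $g_b$ be a $C^\infty$ section on $W$ which is locally congruent modulo $\tau^\beta C^\infty$ to a holomorphic lift of $\gamma_b$. A partition of unity gives such a section, depending linearly on $\gamma_b$. Put
\begin{equation}\label{equ:gr}
g_r=(f-\phi F_{r-1}^N)/\delta_r.
\end{equation}
Modulo $\tau^\beta C^\infty$, the numerator is locally $\delta_r$ times a lift of $\gamma_r$. So $g_r$ is smooth. We have arranged that $F_r=f$, and that $g_b=\gamma_b$ on $D^j$ for all $0\le b\le r$.

Make these choices independently for all $j$. A general choice is admissible, by global generation and because $e>\dim D_i$. It is also transverse, by Sard's theorem, since the universal system is a submersion along its zero set. To see this at a point over $D^j$, vary the $\gamma_{j,b}$; this changes the values of all the $\epsilon_{j,b}$ freely. At a point not over $D^j$, vary the $y_{j,b}$ and add multiples of $\tau_j^\beta$ to $f_j$.

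At each point of $W$, the conditions $f_1=\dots=f_q=0$ have codimension $q$ in the space of choices. So we may also assume that
\begin{equation}\label{equ:dim}
\dim\big(D\cap\{f_1=\dots=f_q=0\}\big)<n+a.
\end{equation}
On $D^j$ we have $f_j=\phi_jg_{j,0}^\mu$. By (\ref{equ:boundary}), the image of $M$ in $W$ is therefore exactly $\{f_1=\dots=f_q=0\}$.

\emph{Step 2: the complex structure.} Let $w\in W$. Over an orbifold chart at $w$ we construct new fibre coordinates on $\mathbf V$ in which $M$ has holomorphic equations. They depend smoothly on the base and holomorphically on the old fibre coordinates. We treat each $j$ separately.

If $w\notin D^j$, use $\epsilon_0,\dots,\epsilon_{r-1}$ as the new coordinates. The $j$-th system is equivalent to the vanishing of these coordinates and of $f$.

If $w\in D^j$, choose holomorphic lifts $g'_b$ of $\gamma_b$ near $w$ for $b<r$, and define $g'_r$ from them by (\ref{equ:gr}). Let $\epsilon'_b$ be the resulting holomorphic equations. Put
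\[
y'_1=y_1+\frac{g'_0-g_0}{\rho_1},\qquad y'_{b+1}=y_{b+1}+\frac{(y'_b)^N-y_b^N+g'_b-g_b}{\rho_{b+1}}.
\]
Each $\rho_b$ divides $\tau^2$. By induction, $y'_b-y_b$ is smooth and divisible by $\tau^{\beta-2b}$. So this is a triangular change of coordinates, equal to the identity modulo $\tau^2$. By construction $\epsilon'_b(y')=\epsilon_b(y)$ for $b<r$, and $\epsilon'_r(y')-\epsilon_r(y)$ is divisible by $\tau^2$. The two systems thus have the same values and first derivatives over $D^j$. Away from $D^j$ both reduce to $f=0$. Hence they have the same zero set, and the holomorphic system is transverse.

We have now covered $M$ by charts in which $M\to W$ is holomorphic with finite fibres. By (\ref{equ:dim}), the part $M^\circ$ of $M$ over $W\setminus D$ is dense. It embeds in $W$. So the transition maps, which are smooth, are holomorphic on a dense set and hence everywhere. Thus $M$ is a compact complex manifold with a finite holomorphic map to $W$, and so it is projective. The image of $[M]$ is the cycle of the scheme $f_1=\dots=f_q=0$, which has the expected dimension and is generically reduced. This proves (ii).

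It remains to compare the stable complex structures. Consider complex structures on the real bundle $T\mathbf V|_M$ with two properties: they induce the given structures on the vertical subbundle and on the quotient $T\cW$, and they make every $d\epsilon_{j,b}$ complex linear. The coordinates above provide such a structure locally. Only the linearity of $d\epsilon_r$ needs checking, and it suffices to check it on $M^\circ$. There $d\epsilon_r$ is complex linear on vertical vectors, and it equals $df/\delta_r$ on vectors tangent to $\epsilon_0=\dots=\epsilon_{r-1}=0$. These two complex subspaces span the tangent space.

The structures with the two properties form an affine space, so a partition of unity gives a global one. It restricts to the holomorphic structure on $TM$, because it does so over $M^\circ$. This proves (i).

\emph{Step 3: connectivity.} Let $\tilde M$ be the pullback to $M$ of the principal $(\mathbb T\times S^1)$-bundle $\tilde Y\times S^{2a+1}\to\cW$. It is a closed manifold. We examine the fibre of $\tilde M\to\tilde Y$ at a point lying over $\bar y\in\bar Y$. Let $x\in\mathbb C^{a+1}$ be homogeneous coordinates on $\CP^a$.

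An index $j$ with $\bar y\notin D^j$ contributes the one homogeneous equation $f_j(x)=0$, its variables being determined by $x$. An index $j$ with $\bar y\in D^j$ contributes $r$ variables and the $r+1$ equations (\ref{equ:boundary}). These are weighted homogeneous polynomial equations, in which $x$ has weight $1$ and $y_b$ has weight $kN^{b-1}$. We obtain a weighted cone $C\subset\mathbb C^{a+1+r'}$ defined by $q+r'$ equations, for some $r'$. Its only point with $x=0$ is the origin. The fibre in question is $C\cap\{|x|=1\}$, which is homeomorphic to the link of $C$.

By a theorem of Hamm \cite{ham}, the link of a germ defined by $v$ equations in $\mathbb C^u$ is $(u-v-2)$-connected, whatever its singularities. So every fibre of $\tilde M\to\tilde Y$ is an $(a-q-1)$-connected compact polyhedron. Smale's Vietoris theorem \cite{sma} now shows that $\tilde M\to\tilde Y$ is $(a-q)$-connected. The same follows for $\tilde M\to\tilde Y\times S^{2a+1}$. Passing to Borel constructions gives (iii).
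\end{proof}

\begin{proposition}\label{prop:X}
For large $k$, the class $z_\sigma(A^k)$ is represented by a projective $n$-fold $X_\sigma$ whose stable complex normal bundle is the pullback of $\xi(A^k)$, such that:
\begin{itemize}
\item[(i)] $X_\sigma\to B$ is $n$-connected and $X_\sigma\to W$ is a finite morphism;
\item[(ii)] the image of $[X_\sigma]$ in $H_{2n}(B;\mathbb Q)$ does not depend on $\sigma$;
\item[(iii)] the canonical bundle of $X_\sigma$ is ample;
\item[(iv)] if $n$ is even, $X_\sigma$ has $S^n\times S^n$ as a connected summand.
\end{itemize}
\end{proposition}
\begin{proof}
Since $M\to W$ is finite, the rank $a$ bundle $T\CP^a\otimes H$ is ample and globally generated on $M$. Let $X_\sigma\subset M$ be the zero set of a general holomorphic section $s$ pulled back from $W$. It is smooth of dimension $n$ and represents $z_\sigma(A^k)$. By the Lefschetz theorem for such bundles (\cite{oko}; see also \cite[\textsection 7.1]{laz}), the inclusion $X_\sigma\to M$ is $n$-connected. Since $a-q>n$, Proposition \ref{prop:M} gives (i).

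The image of $[X_\sigma]$ in $H_{2n}(B;\mathbb Q)=H_{2n}(W;\mathbb Q)$ is Poincar\'e dual to
\[
c_a(T\CP^a\otimes H)\prod_jc_1(L_j\otimes H^\mu),
\]
which proves (ii). The first Chern class of the canonical bundle is the pullback of $c_1(\xi(A^k))$. By (\ref{equ:xi}) this is $k(q\mu+a)c_1(A)$ plus the class of a $\mathbb Q$-divisor on $W$ which is independent of $k$. For large $k$ it is ample on $W$, and (iii) follows.

For (iv), choose holomorphic coordinates $v_0,\dots,v_{n+a-1}$ at a point of $M^\circ$. When $k$ is large, there is a section which agrees at this point, to any prescribed order, with
\[
(v_0^7+v_1^3+v_2^2+\dots+v_n^2,\ v_{n+1},\dots,v_{n+a-1}).
\]
This germ is finitely determined. If we take $s$ general and close to such a section, then $X_\sigma$ contains the Milnor fibre of $v_0^7+v_1^3+v_2^2+\dots+v_n^2$. The Milnor fibre is $(n-1)$-connected and parallelisable. For even $n$, its intersection form is the sum of $\pm E_8$ and two hyperbolic planes. Since $n\ge3$, a hyperbolic pair is represented by two embedded spheres meeting transversally in one point. Their normal bundles are stably trivial with Euler number zero, and hence trivial. A neighbourhood of their union is a punctured $S^n\times S^n$.
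\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:bordism}]
The space $B$ of Section \ref{sec:equations} is simply-connected and of finite type, and it does not depend on $k$. Put
\[
\ell'=\ell\cdot\big|\mathrm{Tors}\,H_{2n}(B;\mathbb Z)\big|\cdot\prod_{i=1}^{2n}\big|H_{2n-i}(B;\pi_i^s)\big|.
\]
By the Atiyah--Hirzebruch spectral sequence, $\ell'$ annihilates the torsion subgroup of $\Omega_{2n}(B;\xi)$ for every oriented $\xi$. Choose $k$ so divisible and so large that Propositions \ref{prop:congruence} and \ref{prop:X} hold for this $\ell'$ and all $\sigma$. Set $\xi=\xi(A^k)$. Then
\begin{equation}\label{equ:final}
\omega(\xi)=0,\qquad [X_\sigma]-\sigma\in\ell'\,\Omega_{2n}(B;\xi)\quad\text{for all }\sigma.
\end{equation}
In particular $[X_\sigma]-[X_0]-\sigma=\ell'w$ for some $w\in\Omega_{2n}(B;\xi)$. We have $\Omega_{2n}(B;\xi)\otimes\mathbb Q=H_{2n}(B;\mathbb Q)$, so the left hand side is torsion by Proposition \ref{prop:X}(ii). Hence $w$ is torsion and $\ell'w=0$. This shows that $[X_\sigma]=[X_0]+\sigma$. The last assertion of the theorem is Proposition \ref{prop:inertia}(i).
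\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Keep the notation of the previous proof and let $X=X_0$. This manifold is simply-connected because $B$ is, and it is spin because $\omega(\xi)=0$.

The Chern classes of $X_\sigma$ are pulled back from those of $-\xi$. By Proposition \ref{prop:X}(ii), all the $X_\sigma$ therefore have the same Chern numbers, and in particular the same Euler characteristic. The morphism $X_\sigma\to W$ is an isomorphism on rational cohomology below degree $n$. Together with Serre duality, this determines the Hodge numbers $h^{u,v}(X_\sigma)$ with $u+v\neq n$. The remaining ones are then determined by the numbers $\chi(\Omega^u)$, which are combinations of Chern numbers. The canonical bundles are ample by Proposition \ref{prop:X}(iii).

Given $\Sigma\in\Theta_{2n}$, choose a framing with class $\sigma\in\pi^s_{2n}$ and put $X_\Sigma=X_\sigma$. We have just proved (iii). The manifolds $X_\Sigma$ and $X\#\Sigma$ have the same Euler characteristic. They also have $n$-connected normal maps to $(B,\xi)$ which both represent $[X]+\sigma$. Theorem \ref{thm:kreck} and Proposition \ref{prop:X}(iv) give (i).

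By (\ref{equ:final}), the class $[X]$ is divisible by $\ell$. So Proposition \ref{prop:inertia}(ii) shows that $X\#\Sigma$ is not diffeomorphic to $X$ when $\Sigma$ is exotic. An orientation-preserving diffeomorphism $X\#\Sigma\cong X\#\Sigma'$ gives a diffeomorphism $X\#(\Sigma-\Sigma')\cong X$, and so forces $\Sigma=\Sigma'$. This proves (ii).
\end{proof}

\section{The alpha invariant}\label{sec:alpha}

Let $n\ge5$ with $n=1\;({\rm mod}\;4)$. The alpha invariant is then a homomorphism $\Omega^{spin}_{2n}\to KO^{-2n}(pt)=\mathbb Z_2$. A simply-connected spin manifold has only one spin structure, so for such manifolds $\alpha$ is a diffeomorphism invariant.

\begin{proof}[Proof of Corollary \ref{cor:alpha}]
There is a homotopy sphere $\Sigma\in\Theta_{2n}$ with $\alpha(\Sigma)=1$; see \cite{hit}. Let $X$ and $X_\Sigma$ be as in Theorem \ref{thm:main}. They have the same Chern and Hodge numbers, and the standard homeomorphism $X\#\Sigma\to X$ preserves Pontryagin classes. We have $\alpha(X_\Sigma)=\alpha(X)+1$, so exactly one of the two has vanishing alpha invariant. That one has a metric of positive scalar curvature by Stolz's theorem \cite{sto}. The other has none, by Hitchin's theorem \cite{hit}.
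\end{proof}

\begin{remark}
The manifold $X$ of Theorem \ref{thm:main} has $b_2(X)=b_2(\bar Y)+1$. We have no control of this number, since $\bar Y$ comes from a resolution of singularities. Our method also does not decide whether $X\#\Sigma$ is projective for a projective manifold $X$ given in advance, such as a hypersurface.
\end{remark}

\end{document}
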